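\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\qbar}{\overline{\mathbb Q}}
\newcommand{\cR}{\mathcal R}
\newcommand{\bF}{\mathbf F}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Exponential integrals with algebraic exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
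\maketitle

\begin{abstract}
We extend the theorems of Siegel--Shidlovskii and Beukers to exponential
integrals over products of intervals and circles, in any dimension, twisted by
rank one connections with arbitrary algebraic exponents. The exponential may be
replaced by any $E$-function. When an exponent is irrational, such integrals are
in general neither $E$-functions nor hypergeometric. As an application, for every
polynomial $P$ of degree $d\geq 1$ with algebraic coefficients and every
irrational algebraic $\alpha$ with positive real part, the $d$ numbers
$\int_0^1x^{\alpha+k-1}e^{P(x)}\dd x$, $0\le k<d$, are algebraically independent
over the field generated by all $E$-values.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the algebraic relations between the values of a class of
exponential integrals whose monodromy need not be quasi-unipotent. We show that
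every such relation is the specialisation of a relation between functions.

We first state the result for integrals over a cube. Let $E$ be an $E$-function,
let $P,Q\in\qbar[x_1,\dots,x_r]$, and let $a_i,b_i$ be algebraic numbers with
positive real part. Writing $B$ for the beta function, consider the entire
function
\begin{equation}\label{eq:intro}
 z\longmapsto\int_{[0,1]^r}E\bigl(zP(x)\bigr)\,Q(x)
 \prod_{i=1}^r\frac{x_i^{a_i-1}(1-x_i)^{b_i-1}}{B(a_i,b_i)}\dd x .
\end{equation}

\begin{theorem}[See Prop.~\ref{prop:integrals} and Cor.~\ref{cor:lifting}]
\label{thm:intro}
Let $f_1,\dots,f_S$ lie in the $\qbar[z]$-algebra generated by the functions
\eqref{eq:intro}, and suppose that $f=(f_1,\dots,f_S)^{\mathsf T}$ satisfies
$f'=Af$ with $A\in M_S(\qbar(z))$. Let $\xi\in\qbar^\times$ not be a pole of $A$.
Then every homogeneous polynomial relation over $\qbar$ between the $f_i(\xi)$ is
the value at $z=\xi$ of a homogeneous relation over $\qbar[z]$ between the $f_i$,
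and
\[
 \trdeg_{\qbar}\qbar\bigl(f_1(\xi),\dots,f_S(\xi)\bigr)
 =\trdeg_{\qbar(z)}\qbar(z)(f_1,\dots,f_S).
\]
\end{theorem}

Call the value of an $E$-function at an algebraic point an \emph{$E$-value}. In
dimension one we obtain the following statement, with no genericity assumption
on $P$.

\begin{theorem}[See \S\ref{sec:interval}]\label{thm:interval}
Let $P\in\qbar[x]$ have degree $d\ge1$, and let $\alpha\in\qbar\setminus\Q$ have
positive real part. The numbers
\[
 \int_0^1x^{\alpha+k-1}e^{P(x)}\dd x,\qquad 0\le k<d,
\]
are algebraically independent over the field generated by all $E$-values.
\end{theorem}

\noindent For instance, $\int_0^1x^{\sqrt2}e^{x^3+x}\dd x$ is transcendental, and
algebraically independent of $e$.

\medskip

An $E$-function is a series $\sum c_lz^l/l!$ with algebraic coefficients which
satisfies a linear differential equation over $\qbar(z)$, and for which the
conjugates and the common denominator of $c_0,\dots,c_n$ are at most $e^{O(n)}$.
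For $E$-functions, the equality of transcendence degrees above is the theorem of
Siegel and Shidlovskii \cite{Sie,Shi}, and the lifting of relations is due to
Beukers \cite{Beu}. If the exponents $a_i,b_i$ are rational, then
\eqref{eq:intro} is an $E$-function and these results apply.

Removing the rationality of the parameters is an old problem in the subject. The
obstruction is arithmetic. The Taylor coefficients of \eqref{eq:intro} involve
quotients $(a)_k/(a+b)_k$ of Pochhammer symbols. For irrational parameters, their
common denominators typically grow like a power of $k!$. This is as large as the
analytic gain in Siegel's method, and it gets worse when one forms products of the
functions.

\subsection{Overview of this article}

We treat the exponents as variables $s=(s_1,\dots,s_m)$. In the basis of binomial
polynomials in $s$, the numerators and denominators of the Taylor coefficients
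have only exponential size. We can therefore construct an auxiliary polynomial of
degree $O(n)$ and size $e^{O(n)}$ for all $s$ at once. Specialising to an
algebraic point $s=\alpha$ costs a factor $n^{O(n)}$, which is affordable if the
order of vanishing at $z=0$ is a large multiple of $n$.

The difficulty is then non-vanishing. The linear system we solve is far from
square, so Shidlovskii's lemma gives nothing. Instead we use contiguity: a
relation at $(z,s)=(1,\alpha)$ gives one at $(1,\alpha+j)$ for every $j$ in a
large box in $\Z^m$. If the relation does not lift, we obtain a polynomial of
degree $O(n)$ and size $e^{O(n)}$ which is non-zero on $\gg n^m$ lines
$s=\alpha+j$, and vanishes on each of them to order at least $n/2$ at $z=1$. An
arithmetic zero estimate shows that there can only be $O(n^m/\log n)$ such lines.

\subsection{Comparison with previous work}

Earlier results on irrational parameters concern hypergeometric series. Galochkin
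\cite{Gal81} determined which of them are $E$-functions. For the others, Osgood
\cite{Osg}, Galochkin \cite{Gal76} and Ivankov \cite{Iva} proved linear
independence results under restrictions on the parameters and on the field of
coefficients, typically $\Q$ or an imaginary quadratic field. We are not aware of
a published transcendence result for the integrals of
Theorem~\ref{thm:interval}. Our proof uses neither explicit Pad\'e approximants
nor a first order recurrence for the coefficients.

Several ingredients have known sources. Passing to the product of the Galois
conjugates and dividing by $z-1$ follows Andr\'e \cite{And2} and Beukers
\cite{Beu}, and Lemma~\ref{lem:prime} is a form of an argument from
\cite{And14}. Taking the auxiliary polynomial in the variables of the adjoint
system is related to the graded Pad\'e approximations of Chudnovsky \cite{Chu};
see also \cite{FR}. The use of binomial polynomials to save factorials goes back
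to Fel'dman. The chain of components in Proposition~\ref{prop:zero} is modelled
on Philippon's zero estimates \cite{Phi} and Faltings's product theorem
\cite{Fal}, and the perturbation in Lemma~\ref{lem:bezout} on Canny's \cite{Can}.
The Galois theory in \S\ref{sec:interval} is of the kind developed in \cite{Ber}.

\subsection*{Outline of structure}

Section~\ref{sec:families} introduces $E$-families and the ring $\cR$ of their
algebraic specialisations. Section~\ref{sec:integrals} shows that twisted
integrals belong to $\cR$. The zero estimate is proved in Section~\ref{sec:zero}.
It is applied in Section~\ref{sec:linear} to linear relations which hold at every
complex embedding. Section~\ref{sec:main} contains the main result and the proofs
of the two theorems above, and Section~\ref{sec:outlook} records what remains
open.

\subsubsection*{Notation and conventions}

\begin{enumerate}
\item $K\subset\C$ is a number field and $\sigma$ runs over its complex
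embeddings. A superscript $\sigma$ means that $\sigma$ is applied to
coefficients. The \emph{house} of $x\in K$ is $\max_\sigma|x^\sigma|$.
\item $\N=\{0,1,\dots\}$, and $\mathbf e_1,\dots,\mathbf e_m$ is the standard
basis of $\Z^m$. We always take $m\ge1$.
\item $\binom sk=\prod_i\binom{s_i}{k_i}$ for $k\in\N^m$, and $|\cdot|$ is the
$\ell^1$-norm.
\item $\Omega=(\C\setminus(-\N))^m$. This set is stable under translation by
$\N^m$, and its algebraic points are stable under Galois conjugation.
\end{enumerate}
We use the following theorem of Andr\'e \cite[Th\'eor\`emes 4.2 and 4.3]{And1}.
Every $E$-function is annihilated by an operator in $\qbar[z,\partial_z]$ which is
the Fourier transform of a Fuchsian operator, has no singularity outside
$\{0,\infty\}$, and has at worst a regular singularity with rational exponents
at $0$.

\section{Families of $E$-functions}\label{sec:families}

In this section we isolate the two properties of \eqref{eq:intro} that the proof
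needs: an arithmetic bound which is uniform in the exponents, and contiguity.

\subsection{Small polynomials}

\begin{definition}
Let $n,C\ge1$. A polynomial $h\in K[z,s]$ is \emph{$(n,C)$-small} if its total
degree is at most $Cn$, and its coordinates in the basis
$\frac{z^l}{l!}\binom sk$ are algebraic integers of house at most $e^{Cn}$.
\end{definition}

\begin{lemma}\label{lem:small}
Let $h_1,h_2$ be $(n,C)$-small. There is a $C'$, depending only on $C$ and $m$,
such that
\[
 h_1+h_2,\quad h_1h_2,\quad \partial_z^kh_1\ \ (k\ge0),\quad
 h_1(z,s+\mathbf e_i),\quad \lcm(1,\dots,\lfloor Cn\rfloor)\,\partial_{s_i}h_1
\]
are $(n,C')$-small, and $|h_1^\sigma(z,x)|\le e^{C'(n+|z|+|x|)}$ on
$\C\times\C^m$.
\end{lemma}

\begin{proof}
In one variable we have
\[
 \binom sk\binom s{k'}=\sum_l\frac{l!}{(l-k)!\,(l-k')!\,(k+k'-l)!}\binom sl,
 \qquad
 \partial_s\binom sk=\sum_{i=1}^k\frac{(-1)^{i-1}}i\binom s{k-i},
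\]
and $\bigl|\binom xk\bigr|\le2^{|x|+k}$. The lemma follows from these, Pascal's
rule, and $\lcm(1,\dots,n)=e^{O(n)}$.
\end{proof}

\subsection{$E$-families}

\begin{definition}\label{def:family}
A series $F(z;s)=\sum_l\varphi_l(s)z^l/l!\in K(s)[[z]]$ is an \emph{$E$-family}
if it has the following two properties.
\begin{enumerate}[(E1)]
\item There is a $C$ such that for every $n\ge1$ there is a $d_n\in K[s]$ for
which $d_n,d_n\varphi_0,\dots,d_n\varphi_n$ are $(n,C)$-small polynomials, and
$d_n$ is a non-zero constant times a product of factors $s_i+l$ with $l\in\N$.
\item The series $\partial_z^kF(z;s+j)$, for $k\in\N$ and $j\in\N^m$, span a
finitely generated $K(s)[z^{\pm1}]$-module.
\end{enumerate}
\end{definition}

By Lemma~\ref{lem:small}, (E1) is preserved by sums, products, $\partial_z$,
$\partial_{s_i}$, the shifts $s\mapsto s+\mathbf e_i$, and multiplication by
$K[z,s]$. For $\partial_{s_i}$ one uses an integer multiple of $d_n^2$ as the new
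denominator. Property (E2) is clearly preserved by sums, products, $\partial_z$
and multiplication by $K[z,s]$.

\begin{lemma}\label{lem:growth}
Let $F$ satisfy \textup{(E1)} and let $\alpha\in K^m\cap\Omega$. There is a $C$
such that
\[
 |F^\sigma(z;\alpha^\sigma+j)|\le e^{C(1+|j|+|z|)}
 \qquad\text{for all }\sigma,\ j\in\N^m,\ z\in\C .
\]
\end{lemma}

\begin{proof}
There is a $c>0$ with $|\alpha_i^\sigma+j_i+l|\ge c(1+l)$ for all $j_i,l\in\N$.
Hence $|d_n^\sigma(\alpha^\sigma+j)|\ge e^{-O(n)}|d_n^\sigma(1,\dots,1)|$. The
number $d_n(1,\dots,1)$ is a non-zero algebraic integer of house $e^{O(n)}$, so
each of its conjugates has modulus at least $e^{-O(n)}$. Lemma~\ref{lem:small} now
gives $|\varphi_n^\sigma(\alpha^\sigma+j)|\le e^{O(1+n+|j|)}$.
\end{proof}

\begin{definition}
A \emph{twisted $E$-function} is a series $F(z;\alpha)$, where $F$ is an
$E$-family in any number of parameters and $\alpha$ is an algebraic point of
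$\Omega$. We write $\cR$ for the set of twisted $E$-functions and put
$\cR'=\cR[1/z]$.
\end{definition}

Two families can be viewed as families in the disjoint union of their parameters.
So $\cR$ is a $\qbar[z]$-algebra of entire functions. It is stable under
$\partial_z$, under $z\mapsto\xi z$ for $\xi\in\qbar^\times$, and under Galois
conjugation of the coefficients. By Andr\'e's theorem it contains the
$E$-functions.

\subsection{Contiguity}

\begin{definition}\label{def:adapted}
An \emph{adapted system} consists of a column vector $\bF$ of $S$ $E$-families
over $K$, a point $\alpha\in K^m\cap\Omega$, a non-zero $\delta\in K[s]$, and
matrices $A\in M_S(K[s,\delta^{-1},z^{\pm1}])$ and
$B_i\in\mathrm{GL}_S(K[s,\delta^{-1},z^{\pm1}])$, with the following properties.
\begin{enumerate}[(a)]
\item $\partial_z\bF=A\bF$, \ $\bF(z;s+\mathbf e_i)=B_i\bF$, \ and \
$\partial_zB_i=A(z,s+\mathbf e_i)B_i-B_iA$.
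\item For every large integer $J$ there is a translate $\Gamma_J\subset\N^m$ of
$\{0,\dots,J-1\}^m$, each point of which can be reached from $0$ in $O(J)$ steps
$\mathbf e_i$ along a path on which $j\mapsto\delta(\alpha+j)$ does not vanish.
\end{enumerate}
\end{definition}

Contiguity relations may degenerate at resonant parameters. The next proposition
shows that this can be repaired by adjoining derivatives in $s$.

\begin{proposition}\label{prop:adapted}
Every $g\in\cR$ is a $K[z^{\pm1}]$-linear combination of the entries of
$\bF(z;\alpha)$, for some adapted system over some number field $K$.
\end{proposition}

\begin{proof}
Write $g=F(z;\alpha_0)$ with $F\ne0$ and $\alpha_0$ defined over $K$. The module
in (E2) is torsion-free over a principal ideal domain, hence free. After clearing
denominators, it has a basis $\bF_0$ whose entries satisfy (E1). Differentiating
and shifting this basis defines matrices $A_0,B_{0,i}$ over $K(s)[z^{\pm1}]$ which
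satisfy (a). A shift preserves linear independence, so $\det B_{0,i}\neq0$. By the
last identity in (a), the logarithmic $z$-derivative of $\det B_{0,i}$ is a
Laurent polynomial in $z$. Hence $\det B_{0,i}$ is a unit of $K(s)[z^{\pm1}]$. Let
$\delta\in K[s]$ be a common denominator of $A_0$ and the $B_{0,i}^{\pm1}$.

Choose $\kappa\in\Z_{>0}^m$ such that the top homogeneous part of $\delta$ has no
zero on $\kappa+[0,1]^m$. A large multiple of any point of $\Z_{>0}^m$ where it is
non-zero will do. There is then an integer $t_0\ge|\kappa|$ such that
$\delta(\alpha_0+t\kappa+j)\ne0$ whenever $t\ge t_0$ and $j\in[0,t]^m$. Put
$\alpha=\alpha_0+t_0\kappa$. Condition (b) holds with
$\Gamma_J=(J-t_0)\kappa+\{0,\dots,J-1\}^m$, using paths through the multiples of
$\kappa$.

Since the $B_{0,i}$ are invertible, we have
\[
 q(s)F(z;s)=c(z,s)\,\bF_0(z;s+t_0\kappa)
\]
for some non-zero $q\in K[s]$ and some row vector $c$ over $K[s,z^{\pm1}]$. Let
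$\gamma$ be a minimal multi-index with $\partial_s^\gamma q(\alpha_0)\ne0$.
Applying $\partial_s^\gamma$ at $s=\alpha_0$ expresses $g$ in terms of
$\bF(z;\alpha)$, where $\bF=(\partial_s^\beta\bF_0/\beta!)_{\beta\le\gamma}$.

This vector is $\bF_0(z;s+\epsilon)$ modulo the $\epsilon_i^{\gamma_i+1}$. It
therefore satisfies (a) for the matrices of multiplication by $A_0(z,s+\epsilon)$
and $B_{0,i}(z,s+\epsilon)$. These matrices, and the inverses of the latter, have
powers of $\delta$ as denominators. The entries of $\bF$ satisfy (E1), and they
satisfy (E2) by (a).
\end{proof}

In particular, every element of $\cR'$ lies in a finitely generated
$\qbar[z^{\pm1}]$-submodule of $\cR'$ which is stable under $\partial_z$.

\section{Twisted integrals}\label{sec:integrals}

We now show that $\cR$ contains the functions \eqref{eq:intro}. The same proof
allows integration over small circles as well, with more general twists.

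Take variables $x=(x_1,\dots,x_r)$ and $y=(y_1,\dots,y_{r'})$. Let $E$ be an
$E$-function over $K$, let $P,Q\in K[x,y^{\pm1}]$, and let
$u_1,\dots,u_q\in K[x,y]$ satisfy $u_h(x,0)=1$. Write $\mathrm{CT}$ for the
constant term in $y$, that is, the mean over a small torus.

\begin{proposition}\label{prop:integrals}
Let $a_i,b_i,\nu_h$ be algebraic numbers, with $a_i$ and $b_i$ of positive real
part. Then
\begin{equation}\label{eq:general}
 \int_{[0,1]^r}\mathrm{CT}\Bigl(E(zP)\,Q\prod_hu_h^{\nu_h}\Bigr)
 \prod_i\frac{x_i^{a_i-1}(1-x_i)^{b_i-1}}{B(a_i,b_i)}\dd x
\end{equation}
is a twisted $E$-function.
\end{proposition}

\begin{proof}
Put $c_i=a_i+b_i$. Writing $u^\nu=u^{\nu-1/2}u^{1/2}$ if necessary, we may assume
that $(a,c,\nu)\in\Omega$. Now regard $s=(a,c,\nu)$ as variables. Let $U$ be the
affine variety over $K(s)$ on which all $x_i$, $1-x_i$, $y_i$, $u_h$ are
invertible. Define a $K(s)$-linear form $\langle\cdot\rangle$ on $\mathcal O(U)$
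as follows: multiply by $\prod u_h^{\nu_h}$, expand in $y$, take the constant
term, and apply
\[
 \prod_i x_i^{p_i}(1-x_i)^{p_i'}\longmapsto
 \prod_i\frac{(a_i)_{p_i}(b_i)_{p_i'}}{(c_i)_{p_i+p_i'}}\qquad(p_i,p_i'\in\Z).
\]
We must show that $F=\langle QE(zP)\rangle$ is an $E$-family.

\emph{Property} (E1). For $l\le n$, the Laurent polynomials $QP^l$ have degree
$O(n)$, and their coefficients have house and common denominator $e^{O(n)}$. Only
the terms with $p=O(n)$ of $u^\nu=\sum_p\binom\nu p(u-1)^p$ contribute to the
constant term. It remains to treat $(a)_p/(c)_p$ for $0\le p\le L=O(n)$. With
$\ell=\lcm(1,\dots,L)$ we have
\[
 \ell\binom{c+L-1}{L}\frac{(a)_p}{(c)_p}
 =\frac{\ell}{\binom Lp}\binom{a+p-1}{p}\binom{c+L-1}{L-p},
\]
and $\binom Lp$ divides $\ell$. The shifted binomial polynomials are
$(n,O(1))$-small by Vandermonde's identity. Thus a suitable integer multiple of
$\prod_i\binom{c_i+L-1}L$ serves as $d_n$.

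\emph{Property} (E2). Put $\mathcal N=K(s)[w,\partial_w]\cdot E(w)$. Let
$\mathcal M$ be the $K(s)[z]$-span of the series $\langle g\,\eta(zP)\rangle$ with
$g\in\mathcal O(U)$ and $\eta\in\mathcal N$. It is stable under $\partial_z$. It
contains every shift of $F$, because a shift multiplies the integrand by a unit of
$\mathcal O(U)$. So it suffices to show that $\mathcal M[1/z]$ is finitely
generated over $K(s)[z^{\pm1}]$.

Let $\mathcal K=\mathcal O(U)\,\omega$ be the regular rank one connection with
\[
 \omega=\prod_i x_i^{a_i-1}(1-x_i)^{b_i-1}\prod_i y_i^{-1}\prod_h u_h^{\nu_h}.
\]
Integration by parts shows that $\langle g\rangle=0$ whenever $g\omega$ is a
partial derivative of an element of $\mathcal K$. Let $t$ and $\partial_t$ act on
$\mathcal N$ as $\partial_w$ and $-w$. By Andr\'e's theorem, $\mathcal N$ is then
regular holonomic on the $t$-line.

The zeroth direct image $\mathcal H$ of $\mathcal K\boxtimes\mathcal N$ under the
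function $\tau=tP$ is regular holonomic \cite[Thm.~6.1.5]{HTT}. Writing
$z=-\partial_\tau$, it is the quotient of $(\mathcal K\otimes\mathcal N)[z]$ by
the images of $\partial_t+zP$ and of the operators $\partial_v+zt\,\partial_vP$,
where $v$ runs over the $x_i$ and $y_i$. The $K(s)[z]$-linear map
$g\omega\otimes\eta\mapsto\langle g\,\eta(zP)\rangle$ kills these images, so
$\mathcal M$ is a quotient of $\mathcal H$. Finally, the localised Fourier
transform $\mathcal H[1/z]$ of a regular holonomic module on the affine line is
finitely generated over $K(s)[z^{\pm1}]$ \cite[\S V.2]{Sab}. To apply these two
results, embed $K(s)$ in $\C$.
\end{proof}

\section{A zero estimate}\label{sec:zero}

No differential equation appears in this section. We show that a small polynomial
can vanish to high order at $z=1$ over only a few points of a grid. Implied
constants depend on $C$, $m$ and $K$, and $n$ is large.

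\begin{lemma}\label{lem:bezout}
Let $\mathcal S_0,\dots,\mathcal S_m$ be sets, each consisting of at most $n^C$
polynomials which are $(n,C)$-small, and put
$\Delta_i=\sum_{h\in\mathcal S_i}c_{i,h}h$. Suppose that, for a Zariski dense set
of complex vectors $c$, the system $\Delta_0=\dots=\Delta_m=0$ has isolated zeros
on the hyperplane $z=1$ of total multiplicity at least $\mu$. Then
$\mu=O(n^{m+1}/\log n)$.
\end{lemma}

\begin{proof}
Let $D=\lceil Cn\rceil$. Let $\epsilon_0,\dots,\epsilon_m$ be polynomials in $s$
of degree at most $D$, with indeterminate coordinates $\epsilon$ in the binomial
basis. Consider the matrix, in binomial bases, of the map
\[
 (h_0,\dots,h_m)\longmapsto\sum_i h_i\,(\Delta_i+\epsilon_i)
\]
from tuples of polynomials in $s$ of degree at most $mD$ to polynomials in $s$ of
degree at most $(m+1)D$. Its entries lie in $K[z,c,\epsilon]$. The map is
surjective when $c=0$ and $(\epsilon_i)=(1,s_1^D,\dots,s_m^D)$. So there is a
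non-zero minor $\Psi(z,c,\epsilon)$ whose size, $O(n^m)$, is the dimension of the
target. It vanishes whenever the $\Delta_i(z,\cdot)+\epsilon_i$ have a common
zero. Let $\Psi_0$ be its non-zero homogeneous part of lowest degree in
$\epsilon$, say of degree $e$.

We claim that $(z-1)^\mu$ divides $\Psi_0$. Fix $c$ in the given dense set. For
$\epsilon$ outside a proper algebraic subset, the zeros of the perturbed system in
$\C^{m+1}$ are simple, by Sard's theorem applied to the constant terms. We may
also assume that they have distinct $z$-coordinates. Indeed, vanishing at $(z,s)$
and at $(z,s')$ with $s\neq s'$ imposes $2m+2$ independent affine conditions on
$\epsilon$, whereas $(z,s,s')$ has only $2m+1$ coordinates.

Take such an $\epsilon$, replace it by $t\epsilon$, and let $t\to0$. By
conservation of multiplicity at the isolated zeros, $t^{-e}\Psi(z,c,t\epsilon)$
vanishes at $\mu$ distinct values of $z$ which tend to $1$. Its limit
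$\Psi_0(z,c,\epsilon)$ is therefore divisible by $(z-1)^\mu$. This holds for a
Zariski dense set of pairs $(c,\epsilon)$, and the claim follows.

Let $\phi\in K[z]$ be a non-zero coefficient of $\Psi_0$ as a polynomial in
$(c,\epsilon)$. Let $\phi_lz^l$ be its lowest term, so that $l=O(n^{m+1})$. When
$|z|=n$ and $(c,\epsilon)$ lies in the unit polydisc, all conjugates of the matrix
entries have modulus at most $e^{O(n)}$. Hence $|\phi^\sigma|\le e^{O(n^{m+1})}$
on $|z|=n$. As $(z-1)^\mu$ divides $\phi^\sigma$, Jensen's formula gives
\[
 |\phi_l^\sigma|\,n^{l+\mu}\le e^{O(n^{m+1})}\qquad\text{for every }\sigma .
\]
On the other hand, $\phi_l$ is a combination, with algebraic integer coefficients,
of numbers $1/(l_1!\,l_2!\cdots)$ with $\sum l_i=l$ and $l_i\le D$. So it has the
denominator $\prod_{p\le D}p^{\lfloor l/(p-1)\rfloor}$, which is at most
$e^{O(l)}n^l$ by Mertens' estimate. Some conjugate therefore satisfies
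$|\phi_l^\sigma|\,n^l\ge e^{-O(l)}$, and $\mu\log n=O(n^{m+1})$.
\end{proof}

\begin{proposition}\label{prop:zero}
Let $\Delta\in K[z,s]$ be $(n,C)$-small, and let
$G=G_1\times\dots\times G_m\subset\C^m$ with $\#G_i\le n$. The number of $x\in G$
for which $\Delta(z,x)$ is a non-zero polynomial vanishing to order at least $n/2$
at $z=1$ is $O(n^m/\log n)$.
\end{proposition}

\begin{proof}
A subvariety of $\C^m$ of pure dimension $i$ and degree $d$ contains at most
$dn^i$ points of $G$. This follows by induction from B\'ezout's theorem, on
cutting each component with a hypersurface $\prod_{x\in G_h}(s_h-x)=0$ which does
not contain it.

Put $k=\lfloor n/(2m+4)\rfloor$. For $0\le l\le m+1$, let $I_l\subset\C[z,s]$ be
the ideal generated by the $\partial_z^h\Delta$ with $h\le lk$, and let $V_l$ be
its zero set. If $x$ is as in the statement, then $(1,x)\in V_{m+1}$. Choose
irreducible components $W_l$ of $V_l$ with
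$W_0\supset\dots\supset W_{m+1}\ni(1,x)$. Their dimensions lie between $0$ and
$m$, so two consecutive ones coincide. Thus $(1,x)$ lies on a common component $W$
of some $V_l$ and $V_{l+1}$. Since $\Delta(z,x)\ne0$, this component is not
invariant under translation in $z$.

We fix $l$ and $i=\dim W$, and count the points of $\{1\}\times G$ on all such
$W$. Note that
\begin{equation}\label{eq:jet}
 \partial_z^hg\text{ vanishes on }W\qquad\text{for all }g\in I_l\text{ and }h\le k .
\end{equation}

\emph{Components contained in $z=1$.} Take $m+1-i$ general linear combinations of
the generators of $I_l$. Every component of their zero set which is not contained
in $V_l$ has dimension $i$. So each $W$ is still a component of this zero set. Add
$i$ general linear combinations of the $\binom sh$ with $|h|\le n$. By Bertini's
theorem, they meet each $W$ in $n^i\deg W$ distinct points which lie on no other
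component. These points are isolated zeros of the resulting $m+1$ equations, and
each has multiplicity greater than $k$ by \eqref{eq:jet}. Lemma~\ref{lem:bezout}
gives $kn^i\sum\deg W=O(n^{m+1}/\log n)$. These components therefore contain
$O(n^m/\log n)$ points of $\{1\}\times G$.

\emph{The other components.} Each of these meets $z=1$, so it dominates the
$z$-line. Let $d_W$ be the degree of its generic fibre, which has dimension $i-1$.
Then $W\cap\{z=1\}$ has pure dimension $i-1$ and degree at most $d_W$.

Let $\mathfrak p$ be the ideal of $W$. It is not stable under $\partial_z$, so
there is a $g_0\in\mathfrak p$ with $\partial_zg_0\notin\mathfrak p$. The ideals
\[
 \mathfrak q_t=\{g:\ \partial_z^hg\in\mathfrak p\text{ for all }h\le t\}
\]
are $\mathfrak p$-primary, and $g_0^t\in\mathfrak q_{t-1}\setminus\mathfrak q_t$.
By \eqref{eq:jet} we have $I_l\subset\mathfrak q_k$, so $\C[z,s]/I_l$ has length
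greater than $k$ at $\mathfrak p$. B\'ezout's inequality with multiplicities over
the field $\C(z)$ (see \cite[\S3]{Phi}) gives $k\sum d_W\le(Cn)^{m+1-i}$. These
components contain at most $n^{i-1}\sum d_W=O(n^{m-1})$ points of $\{1\}\times G$.
\end{proof}

\section{Linear relations which hold at every embedding}\label{sec:linear}

This section contains the transcendence argument. We fix an adapted system as in
Definition~\ref{def:adapted} and put $f(z)=\bF(z;\alpha)$.

\begin{proposition}\label{prop:linear}
Let $\lambda\in K^S$ be a row vector with $\lambda^\sigma f^\sigma(1)=0$ for every
$\sigma$. Then there is a row vector $\rho\in K[z]^S$ with $\rho f=0$ and
$\rho(1)=\lambda$.
\end{proposition}

We assume for the rest of the section that there is no such $\rho$, and derive a
contradiction.

\subsection{The adjoint system}

Let $Y\in\mathrm{GL}_S(K[[z-1]])$ solve $Y'=-YA(z,\alpha)$ with
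$Y(1)=\mathrm{Id}$. Every $Y^\sigma$ converges on $|z-1|<1$, and there is an
integer $c\ge1$ such that all $c^kY^{(k)}(1)$ have algebraic integer entries. The
product $Y^\sigma f^\sigma$ is constant. For a row vector $w\in\C^S$, put
$\theta_\sigma(w)=wf^\sigma(1)$. Below, $v=(v_1,\dots,v_S)$ is a row vector of
indeterminates.

\begin{lemma}\label{lem:orbit}
For each $\sigma$ there is a connected complex submanifold $Z_\sigma\subset\C^S$
containing $\lambda^\sigma$ such that
\begin{enumerate}[(i)]
\item if $Q\in\C(z)[v]$ and $Q(\lambda^\sigma Y^\sigma)=0$, then $Q(wY^\sigma)=0$
for all $w\in Z_\sigma$;
\item $\theta_\sigma$ is not identically zero on $Z_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $\sigma$. Let $\mathcal G$ be the differential Galois group of $\C(z,Y)$
over $\C(z)$. It acts by $g(Y)=C_gY$ with constant matrices $C_g$. Let
$Z=\{\lambda C_g:g\in\mathcal G^\circ\}$. Then (i) is clear.

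The entries of $f=Y^{-1}f(1)$ are entire, so $\C(z)$ is algebraically closed in
$\C(z,f)$. The stabiliser of $f$ therefore meets every component of $\mathcal G$,
and $\mathcal Gf=\mathcal G^\circ f$. We have
$\theta(\lambda C_g)=\lambda\,(g^{-1}f)(1)$. So if (ii) fails, $\lambda$
annihilates the values at $1$ of the complex span $\mathcal U$ of $\mathcal Gf$.

The annihilator of $\mathcal U$ in $\C(z,Y)^S$ is $\mathcal G$-stable, hence
defined over $\C(z)$. Thus the module of relations $\{\rho\in\C[z]^S:\rho f=0\}$
has rank $S-\dim\mathcal U$. It is saturated, so its values at $1$ fill the
annihilator of $\mathcal U(1)$, which contains $\lambda$. The conditions
$\rho f=0$ and $\rho(1)=\lambda$ are linear equations over $K$ in the coefficients
of $\rho$. They therefore have a solution over $K$, contrary to our assumption.
\end{proof}

Let $M$ be a large integer, to be fixed below, and let $n\to\infty$. Put
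\[
 \Lambda=\lfloor M^{1/(m+2)}\rfloor,\qquad N=\Lambda n,\qquad
 J=\lfloor n/M\rfloor,\qquad D=2S^2M .
\]
The constants $C_1,\dots,C_4$ below depend on the system and on $\lambda$, but
\emph{not} on $M$, $n$ or $j$. Constants which may depend on $M$ are indicated by
$O_M$ and $\gg_M$. The word \emph{small} now means $(n,O_M(1))$-small.

For $j\in\Gamma_J$, put $f_j(z)=\bF(z;\alpha+j)$. Following a path from $0$ to $j$
gives $f=T_jf_j$, where $T_j\in\mathrm{GL}_S(K[z^{\pm1}])$ is a product of $O(J)$
matrices $B_i^{-1}(z,\alpha+j')$ with $|j'|=O(J)$. Each factor has bounded degree,
and its coefficients have house and denominator $J^{O(1)}$. Therefore $T_j$ has an
integer denominator at most $J^{C_1J}$, and the entries of $T_j^\sigma$ are
bounded by $J^{C_1J}$ on $|z-1|\le\frac12$.

Put $Y_j=YT_j$. By Definition~\ref{def:adapted}(a),
\begin{equation}\label{eq:Yj}
 Y_j'=-Y_jA(z,\alpha+j),\qquad wY_j^\sigma f_j^\sigma=\theta_\sigma(w).
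\end{equation}

\subsection{The auxiliary polynomial}

\begin{lemma}\label{lem:aux}
If $M$ is large enough, then for all large $n$ there are a polynomial
$\Phi=\sum_{i<M}\Phi_i(z,s,v)X^i$ and a subset $\Gamma'\subset\Gamma_J$ with
$\#\Gamma'\gg_Mn^m$, such that
\begin{enumerate}[(i)]
\item $\Phi$ has degree less than $n$ in $z$ and in each $s_h$, and degree less
than $SM$ in each $v_h$;
\item the coefficient in $\Phi$ of each monomial in $v,X$ is small;
\item for $j\in\Gamma'$, the polynomial $\Phi(z,\alpha+j,v,X)$ is non-zero, and
$\Phi\bigl(z,\alpha+j,v,vf_j(z)\bigr)$ is divisible by $z^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first look for a non-zero $\Phi^0$ which satisfies (i), has rational integer
coordinates in the basis $\frac{z^l}{l!}\binom skv^\beta X^i$, and satisfies
\begin{equation}\label{eq:origin}
 \Phi^0\bigl(z,s,v,v\bF(z;s)\bigr)\equiv0\pmod{z^N}
\end{equation}
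identically in $s$ and $v$. There are $n^{m+1}M(SM)^S$ unknowns.

Choose denominators $d_n$ as in (E1), common to all entries of $\bF$. Consider a
product of at most $M$ Taylor coefficients of these entries, with indices
$l_1\ge l_2\ge\cdots$ of sum less than $N$. Then $l_h\le N/h$. So multiplying by
$\mathfrak d=\prod_{h\le M}d_{\lceil N/h\rceil}$ turns this product into a small
polynomial of degree $O(N\log M)$.

It follows that $\mathfrak d$ times the coefficient of $v^\beta z^l/l!$ in
\eqref{eq:origin}, for $l<N$, is a linear form in the unknowns whose coefficients
are small polynomials in $s$ of degree less than $C_2N\log M$. Expanding in the
binomial basis and in an integral basis of $K$ gives at most
\[
 [K:\Q]\cdot N\cdot\bigl((S+1)M\bigr)^S\cdot(C_2N\log M+1)^m
\]
equations, with integer coefficients of size $e^{O_M(n)}$. The ratio of equations
to unknowns is $O\bigl(\Lambda^{m+1}(\log M)^m/M\bigr)$, which is less than
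$\frac12$ for large $M$. Siegel's lemma provides a solution $\Phi^0\ne0$
satisfying (ii).

A non-zero polynomial in $s$ of degree at most $mn$ has total multiplicity at most
$mnJ^{m-1}$ on the grid $\alpha+\Gamma_J$ \cite[Lemma~8]{DKSS}. So for at least
half of the $j\in\Gamma_J$, the order of vanishing of $\Phi^0$ along $s=\alpha+j$
is at most $4mM$. By the pigeonhole principle, there is a multi-index $\gamma$
with $|\gamma|\le4mM$ such that, for $\gg_Mn^m$ values of $j$, this order is
$|\gamma|$ and $\partial_s^\gamma\Phi^0$ is non-zero at $s=\alpha+j$. Let
$\Gamma'$ be the set of these $j$.

By Lemma~\ref{lem:small}, some positive integer multiple $\Phi$ of
$\partial_s^\gamma\Phi^0$ satisfies (ii). To obtain (iii), apply
$\partial_s^\gamma$ to \eqref{eq:origin} at $s=\alpha+j$. The coefficients of
$\bF$ are regular there, and the lower derivatives of $\Phi^0$ vanish.
\end{proof}

\subsection{Vanishing at $z=1$}

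The polynomial $\Phi$ might vanish identically along the solution
$v=\lambda Y_j$, $X=0$. We therefore work with an initial form. Fix $j\in\Gamma'$
and put
\[
 \widetilde\Phi_i(z,w)=\Phi_i\bigl(z,\alpha+j,wY_j(z)\bigr)\in K[[z-1]][w].
\]
These are not all zero. Let $e$ be the least of their orders of vanishing at
$w=\lambda$, and let $i$ be the least index for which it is attained. Choose
$\beta$ with $|\beta|=e$ such that the coefficient $g_j\in K[[z-1]]$ of
$(w-\lambda)^\beta$ in $\widetilde\Phi_i$ is non-zero.

\begin{lemma}\label{lem:vanish}
If $M$ is large enough, then for all large $n$ and all $j\in\Gamma'$, the series
$g_j$ vanishes to order at least $n$ at $z=1$.
\end{lemma}

\begin{proof}
Fix $\sigma$ and omit it from the notation. The function
$\Phi(z,\alpha+j,v,vf_j(z))$ is a polynomial in $v$ of degree at most $D$, with
entire coefficients. By Lemmas~\ref{lem:small} and~\ref{lem:growth}, these
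coefficients are bounded by $e^{O_M(n)}$ on $|z|=n$. By Schwarz's lemma they are
bounded by $e^{O_M(n)}n^{-N}$ on $|z|\le2$. Substituting $v=wY_j(z)$ and using
\eqref{eq:Yj}, we get
\[
 R(z,w)=\sum_{h<M}\theta(w)^h\,\widetilde\Phi_h(z,w).
\]
Since $JD\le2S^2n$, the coefficients of $R$ as a polynomial in $w$ are bounded by
\begin{equation}\label{eq:upper}
 e^{O_M(n)}\,n^{-N+C_3n}\qquad\text{on }|z-1|\le\tfrac12 .
\end{equation}

As $Y_j$ is invertible, the order of vanishing of $\widetilde\Phi_h$ at a point
$w$ is determined by which $v$-derivatives of $\Phi_h(z,\alpha+j,v)$ vanish at
$v=wYT_j$. By Lemma~\ref{lem:orbit}(i), this order is at least as large at every
$w\in Z$ as it is at $\lambda$. So on $Z$ it is at least $e$ for all $h$, and
greater than $e$ for $h<i$. For $w\in Z$, Leibniz's rule gives
\[
 \partial_w^\beta R(z,w)=\theta(w)^iH(z,w),\qquad\text{where}\quad
 H=\sum_{h\ge i}\theta^{h-i}\,\partial_w^\beta\widetilde\Phi_h .
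\]
Since $\theta(\lambda)=0$, we have $H(z,\lambda)=\beta!\,g_j(z)$.

Fix a compact neighbourhood $Z_0$ of $\lambda$ in $Z$. By
Lemma~\ref{lem:orbit}(ii), the zeros of $\theta$ are nowhere dense in $Z$. Hence
any polynomial $H_1$ such that $\theta^iH_1$ vanishes on $Z_0$ satisfies
$H_1(\lambda)=0$. On the finite-dimensional space of polynomials of degree at most
$D$, we therefore have
\[
 |H_1(\lambda)|\le O_M(1)\,\sup_{Z_0}|\theta^iH_1| .
\]
Neither $Z_0$ nor $\theta$ depends on $j$ or $n$. Thus $g_j^\sigma$ satisfies a
bound of the form \eqref{eq:upper} for every $\sigma$. By Cauchy's inequality, so
do its first $n$ Taylor coefficients at $z=1$.

We now find a denominator for these coefficients. The polynomials
$\frac{z^l}{l!}\binom{\alpha+j}k$ contribute $e^{O(n)}n!^{m+1}$. The matrix $T_j$
contributes $J^{C_1JD}\le n^{2C_1S^2n}$, and $\lambda$ contributes $O_M(1)$. The
series $\sum x_k(z-1)^k/(c^kk!)$ with algebraic integers $x_k$ form a ring which
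contains $z^{\pm1}$ and the entries of $Y$, so all products of these contribute
only $c^nn!$. Altogether there is a denominator at most $e^{O_M(n)}n^{C_4n}$.

Now fix $M$ so large that Lemma~\ref{lem:aux} holds and $\Lambda>C_3+C_4$. For
large $n$, each of the first $n$ coefficients, multiplied by this denominator, is
an algebraic integer of house less than $1$. It is therefore zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Let $\mathcal V$ be the space of polynomials in $v$ of degree at most $D$. Put
$\nabla=\partial_z-\sum_h(vA)_h\,\partial_{v_h}$. This is a connection on
$K[s,\delta^{-1},z^{\pm1}]\otimes\mathcal V$, and it commutes with specialisation
of $s$.

Fix $j\in\Gamma'$, take $i$ and $\beta$ as above, and put
$\phi=\Phi_i(z,\alpha+j,v)$. Let $\mathcal O$ be the local ring of $K[z]$ at
$z=1$. Let $\psi:\mathcal O\otimes\mathcal V\to K[[z-1]]$ send $Q$ to the
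coefficient of $(w-\lambda)^\beta$ in $Q(wY_j)$. It is $\mathcal O$-linear,
$\psi(\phi)=g_j$, and $\psi\nabla=\partial_z\psi$ by \eqref{eq:Yj}.

Let $r=O_M(1)$ be the dimension of the $K(z)$-span of the $\nabla^l\phi$, so that
$\phi,\dots,\nabla^{r-1}\phi$ is a basis of it. The intersection $\mathcal L$ of
this span with $\mathcal O\otimes\mathcal V$ is free of rank $r$ and stable under
$\nabla$. Thus $\psi(\mathcal L)$ is non-zero and stable under $\partial_z$, and
so it contains a unit.

Let $U$ be the matrix expressing $\phi,\dots,\nabla^{r-1}\phi$ in a basis of
$\mathcal L$. By Lemma~\ref{lem:vanish}, the series
$\psi(\nabla^l\phi)=g_j^{(l)}$ with $l<r$ vanish to order greater than $n-r$. By
Cramer's rule, so does every element of $\det(U)\,\psi(\mathcal L)$, and hence so
does $\det U$. Consequently all $r\times r$ minors of
$(\phi,\dots,\nabla^{r-1}\phi)$ in the monomial basis of $\mathcal V$ vanish to
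order greater than $n-r$ at $z=1$. At least one of them is non-zero.

The index $i$, the rank $r$ and the position of a non-zero minor can be taken to
be the same for $\gg_Mn^m$ values of $j$. Take the corresponding minor of
$(\Phi_i,\dots,\nabla^{r-1}\Phi_i)$, with $s$ variable. Multiply it by a power of
$z\delta$ and by a positive integer, both independent of $n$, to clear
denominators. By Lemma~\ref{lem:small}, the result is a small polynomial
$\Delta(z,s)$. For $\gg_Mn^m$ points $x$ of the grid $\alpha+\Gamma_J$, the
polynomial $\Delta(z,x)$ is non-zero and vanishes to order at least $n/2$ at
$z=1$. For large $n$ this contradicts Proposition~\ref{prop:zero}.
\end{proof}

\section{Algebraic relations between values}\label{sec:main}

It remains to pass from relations at every embedding to relations at a single
one.

\begin{lemma}\label{lem:prime}
The ideal $(z-1)\cR'$ of $\cR'$ is prime.
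\end{lemma}

\begin{proof}
Put $\widehat\cR=\cR'\otimes_{\qbar[z^{\pm1}]}\qbar[[z-1]]$. The elements of
$\operatorname{Frac}\cR$ are meromorphic on $\C$, so $\qbar(z)$ is algebraically
closed in $\operatorname{Frac}\cR$. Hence
$\operatorname{Frac}\cR\otimes_{\qbar(z)}\qbar((z-1))$ is a domain, and so is its
subring $\widehat\cR$. For $g\in\cR'$, put
\[
 \pi(g)=\sum_{k\ge0}g^{(k)}\otimes\frac{(1-z)^k}{k!}.
\]
By Proposition~\ref{prop:adapted}, the $g^{(k)}$ lie in a finitely generated
submodule, so the sum defines an element of $\widehat\cR$. The map $\pi$ is a ring
homomorphism by Leibniz's rule. It satisfies $\pi(z-1)=0$ and
$\pi(g)\equiv g\pmod{z-1}$. Its kernel is therefore $(z-1)\cR'$.
\end{proof}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $g$ be a twisted $E$-function and let $\xi\in\qbar^\times$. If $g(\xi)=0$,
then $g/(z-\xi)\in\cR'$.
\end{theorem}

\begin{proof}
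By scaling we may assume that $\xi=1$. Let $G\in\cR\cap\Q[[z]]$ be the product of
the Galois conjugates of $g$, so that $G(1)=0$. By
Proposition~\ref{prop:adapted}, we can write $G=\lambda(z)f(z)$ for an adapted
system and a row vector $\lambda(z)$ over $K[z^{\pm1}]$. For every $\sigma$ we
have $\lambda(1)^\sigma f^\sigma(1)=G(1)=0$.

Proposition~\ref{prop:linear} gives $\rho$ with $\rho f=0$ and
$\rho(1)=\lambda(1)$. Then $G=(\lambda-\rho)f\in(z-1)\cR'$. By
Lemma~\ref{lem:prime}, some conjugate of $g$ lies in this ideal. The ideal is
Galois stable, so it contains $g$.
\end{proof}

\begin{corollary}\label{cor:lifting}
Theorem~\ref{thm:intro} holds for arbitrary $f_1,\dots,f_S\in\cR$.
\end{corollary}

\begin{proof}
Let $\mathcal O$ be the local ring of $\qbar[z]$ at $\xi$. Let $\mathcal M$ be the
$\mathcal O$-span of the monomials of degree $d$ in the $f_i$. It is stable under
$\partial_z$. Suppose that $Q$ is homogeneous of degree $d$ and $Q(f(\xi))=0$.

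By Theorem~\ref{thm:main} and Proposition~\ref{prop:adapted}, the function
$h=Q(f)/(z-\xi)$ lies in a finitely generated $\partial_z$-stable
$\mathcal O$-module $\mathcal M_1\supset\mathcal M$. A finitely generated
$\mathcal O$-module with a connection is torsion-free. Applying this to
$\mathcal M_1/\mathcal M$ shows that $h=Q_1(f)$ for a homogeneous $Q_1$ of degree
$d$ over $\mathcal O$. After clearing denominators, $Q-(z-\xi)Q_1$ is the required
lift.

Now adjoin the function $1$. In each degree the module of functional relations is
saturated, so its rank is the dimension of the space of relations between the
values. The two Hilbert functions therefore agree, and so do the transcendence
degrees.
\end{proof}

Together with Proposition~\ref{prop:integrals}, this proves
Theorem~\ref{thm:intro}, and its analogue for the integrals \eqref{eq:general}.

\subsection{Integrals over an interval}\label{sec:interval}

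We now prove Theorem~\ref{thm:interval}. Since $e^{P(1)}$ is a non-zero $E$-value,
we may assume that $P(1)=0$. Put
\[
 I_k(z)=\int_0^1x^{\alpha+k-1}e^{zP(x)}\dd x,\qquad
 I=(I_0,\dots,I_{d-1})^{\mathsf T}.
\]
These functions lie in $\cR$, because $B(\alpha,1)=1/\alpha$ is algebraic. Write
$x^kP=xP'h_k+r_k$ with $\deg r_k<d$. Then $h_k$ has degree $k$ and leading
coefficient $1/d$. If $h_{k,l}$ and $r_{k,l}$ denote the coefficients of $x^l$,
integration by parts gives
\begin{equation}\label{eq:system}
 zI_k'=h_k(1)-\sum_{l\le k}(\alpha+l)h_{k,l}I_l+z\sum_{l<d}r_{k,l}I_l,
 \qquad 0\le k<d .
\end{equation}

Let $V$ be the solution space of the associated homogeneous system. Its exponents
at $0$ are the numbers $-(\alpha+k)/d$. So no eigenvalue of the monodromy on $V$
is a root of unity.

The homogeneous system is semisimple. Indeed, it is the system of the module
\[
 \C(z)[x^{\pm1}]x^\alpha\big/(\partial_x+zP')\,\C(z)[x^{\pm1}]x^\alpha,
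\]
which is the generic fibre of the Fourier transform of
$P_+(\C[x^{\pm1}]x^\alpha)$. As $P$ is finite and $\alpha\notin\Z$, this direct
image is the minimal extension of a local system induced from a character of a
subgroup of finite index. Such a local system is semisimple.

\begin{lemma}\label{lem:linind}
The functions $1,I_0,\dots,I_{d-1}$ are linearly independent over $\C(z)$.
\end{lemma}

\begin{proof}
Suppose that $\sum_lz^l\int_0^1x^{\alpha-1}Q_l(x)e^{zP}\dd x$ is rational, where
the $Q_l$ have degree less than $d$ and are not all zero. Being entire, it is a
polynomial. Put $L(y)=\int_0^1x^{\alpha-1}(x-y)^{-1}\dd x$, and let
$x_1(t),\dots,x_d(t)$ be the roots of $P(x)=t$. Taking the Laplace transform and
using partial fractions, we find that
\begin{equation}\label{eq:laplace}
 \sum_l(-\partial_t)^l\sum_{i=1}^d\frac{Q_l(x_i)}{P'(x_i)}L(x_i)
\end{equation}
is a rational function of $t$.

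Integration by parts gives $(y^{1-\alpha}L)'=y^{-\alpha}/(y-1)$. So near $y=1$,
every branch of $L$ is $y^{\alpha-1}\log(y-1)$ plus a holomorphic function. No
logarithm occurs at any other finite point, since $\alpha\notin\Z$. Continue
\eqref{eq:laplace} to a punctured neighbourhood of $t=0$. The coefficient of
$\log t$ must vanish, which gives
\[
 \sum_{x_i(0)=1}x_i^{\alpha-1}q(x_i)=0,\qquad\text{where}\quad
 x^{\alpha-1}q(x)=\sum_l\Bigl(-\frac1{P'}\partial_x\Bigr)^l
 \frac{x^{\alpha-1}Q_l}{P'} .
\]

Here $q$ is a rational function. The ratio of two distinct branches with
$x_i(0)=1$ is a non-constant algebraic function, so its $\alpha$-th power is
transcendental. These $x_i^{\alpha}$ solve first order linear equations with
algebraic coefficients, so they are linearly independent over the algebraic
functions. Hence $q=0$.

But if $Q_l\ne0$, the $l$-th term in the definition of $x^{\alpha-1}q$ grows
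exactly like $x^{\alpha+\deg Q_l-d(l+1)}$ at infinity, because $\alpha\notin\Z$.
These exponents are distinct, so $q\ne0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
By Andr\'e's theorem, any finite set of $E$-values occurs among the entries of
$g(1)$, where $g$ is a vector of $E$-functions solving a system with no
singularity in $\C^\times$ and with quasi-unipotent monodromy. We first show that
the $I_k$ are algebraically independent over $\C(z,g)$.

The differential Galois group $\mathcal G$ of \eqref{eq:system} acts faithfully on
the affine space $I+V$ of its solutions. Let $W\subset V$ be its subgroup of
translations. Since $V$ is semisimple, $\mathcal G/W$ is reductive, so it has a
fixed point in $(I+V)/W$. The monodromy has a unique fixed point there, namely the
class of the entire solution $I$. So $\mathcal G$ fixes $I$ modulo $W$.

If $W\ne V$, then some non-zero row vector $\rho$ over $\C(z)$ annihilates the
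$\mathcal G$-stable subspace $W$. The function $\rho I$ is then
$\mathcal G$-invariant, hence rational. This contradicts Lemma~\ref{lem:linind},
so $W=V$.

Let $\mathcal G'\subset\mathcal G$ be the Galois group of \eqref{eq:system} over
the Picard--Vessiot field of the system for $g$. It is a normal subgroup, and
$\mathcal G/\mathcal G'$ is a quotient of the Galois group of that system. So the
monodromy acts on $V/(V\cap\mathcal G')$ with roots of unity as eigenvalues. This
forces $V\subset\mathcal G'$. The orbit of $I$ under $\mathcal G'$ therefore has
dimension $d$, which proves the functional independence.

Finally, by Corollary~\ref{cor:lifting} applied to $(1,I,g)$, any polynomial
relation between $I(1)$ and $g(1)$ lifts to a relation between $I$ and $g$.
Consider the lift as a polynomial in the $I_k$. Each of its coefficients vanishes
identically as a function of $z$, and hence vanishes at $z=1$. So the original
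relation is trivial over $\qbar(g(1))$.
\end{proof}

\section{Conclusion and outlook}\label{sec:outlook}

For the integrals considered here, the rationality of the exponents plays no role
in the Siegel--Shidlovskii theorem. It is enough that the exponents are algebraic
and can be varied in a family with contiguity relations.

Our results have two limitations. First, we have verified (E1) only for products
of intervals and circles. It is natural to ask whether it holds for the twisted de
Rham cohomology of any smooth affine variety with any finite set of invertible
functions. The proof of (E2) does not use the shape of the variety, so (E1) is the
missing input in that generality.

Second, the integrals \eqref{eq:intro} are divided by beta values, about which we
prove nothing. Integrals over non-compact cycles of rapid decay likewise involve
values of the gamma function as connection constants. The relations which involve
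these constants remain out of reach of the method.

\begin{thebibliography}{DKSS13}
\bibitem[And00a]{And1} Y.~Andr\'e, S\'eries Gevrey de type arithm\'etique, I.
Th\'eor\`emes de puret\'e et de dualit\'e, \emph{Ann. of Math.} 151 (2000),
705--740.
\bibitem[And00b]{And2} Y.~Andr\'e, S\'eries Gevrey de type arithm\'etique, II.
Transcendance sans transcendance, \emph{Ann. of Math.} 151 (2000), 741--756.
\bibitem[And14]{And14} Y.~Andr\'e, Solution algebras of differential equations and
quasi-homogeneous varieties: a new differential Galois correspondence, \emph{Ann.
Sci. \'Ec. Norm. Sup\'er.} 47 (2014), 449--467.
\bibitem[Ber01]{Ber} D.~Bertrand, Unipotent radicals of differential Galois
groups, \emph{Math. Ann.} 321 (2001), 645--666.
\bibitem[Beu06]{Beu} F.~Beukers, A refined version of the Siegel--Shidlovskii
theorem, \emph{Ann. of Math.} 163 (2006), 369--379.
\bibitem[Can90]{Can} J.~Canny, Generalised characteristic polynomials, \emph{J.
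Symbolic Comput.} 9 (1990), 241--250.
\bibitem[Chu84]{Chu} G.~V.~Chudnovsky, On some applications of diophantine
approximations, \emph{Proc. Natl. Acad. Sci. USA} 81 (1984), 1926--1930.
\bibitem[DKSS13]{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan, Extensions to
the method of multiplicities, with applications to Kakeya sets and mergers,
\emph{SIAM J. Comput.} 42 (2013), 2305--2328; arXiv:0901.2529.
\bibitem[Fal91]{Fal} G.~Faltings, Diophantine approximation on abelian varieties,
\emph{Ann. of Math.} 133 (1991), 549--576.
\bibitem[FR23]{FR} S.~Fischler and T.~Rivoal, Rational approximations to values of
$E$-functions, arXiv:2312.12043.
\bibitem[Gal76]{Gal76} A.~I.~Galochkin, Arithmetic properties of the values of
certain entire hypergeometric functions, \emph{Sibirsk. Mat. Zh.} 17 (1976).
\bibitem[Gal81]{Gal81} A.~I.~Galochkin, Criterion for membership of hypergeometric
Siegel functions in a class of $E$-functions, \emph{Math. Notes} 29 (1981), 3--8.
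\bibitem[HTT08]{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules,
perverse sheaves, and representation theory}, Birkh\"auser, 2008.
\bibitem[Iva91]{Iva} P.~L.~Ivankov, On arithmetic properties of the values of
hypergeometric functions, \emph{Mat. Sb.} 182 (1991).
\bibitem[Osg66]{Osg} C.~F.~Osgood, Some theorems on diophantine approximation,
\emph{Trans. Amer. Math. Soc.} 123 (1966), 64--87.
\bibitem[Phi86]{Phi} P.~Philippon, Lemmes de z\'eros dans les groupes
alg\'ebriques commutatifs, \emph{Bull. Soc. Math. France} 114 (1986), 355--383.
\bibitem[Sab07]{Sab} C.~Sabbah, \emph{Isomonodromic deformations and Frobenius
manifolds}, Springer, 2007.
\bibitem[Shi89]{Shi} A.~B.~Shidlovskii, \emph{Transcendental numbers}, de Gruyter,
1989.
\bibitem[Sie29]{Sie} C.~L.~Siegel, \"Uber einige Anwendungen diophantischer
Approximationen, \emph{Abh. Preuss. Akad. Wiss. Phys.-Math. Kl.} 1 (1929).
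\end{thebibliography}

\end{document}
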